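\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\ID}{\mathbb{D}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\Gm}{\widehat{\mathbb{G}}_m}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
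\newcommand{\bU}{\mathbf{U}}
\newcommand{\sfK}{\mathsf{K}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Spf}{\mathrm{Spf}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ur}{\mathrm{ur}}

\title{Testing crystallinity along one sequence of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a $\IZ_p$-local system on a connected rigid space with good reduction is crystalline (resp.\ semi-stable) as soon as it is so at one unramified point and at infinitely many terms of an explicit sequence of classical points. The sequence lies in a single residue disc and does not depend on the local system. We also determine all sets of classical points that test these properties Zariski locally, and we show that the special points of Shimura varieties with good reduction are effective, answering a question of Guo and Yang.
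\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Pointwise criteria}
Let $K$ be a complete discretely valued field of characteristic $0$ whose residue field $k$ is perfect of characteristic $p$, and let $X$ be a connected smooth $p$-adic formal scheme over $\sO_K$ of relative dimension $d\geq 1$. A $\IZ_p$-local system $T$ on the generic fiber $X_\eta$ gives a Galois representation at every classical point. One would like to recognize the $p$-adic Hodge theoretic type of $T$ from as few of these representations as possible. Two theorems frame the problem.
\begin{enumerate}[label=\upshape{(\Roman*)}]
\item By Liu--Zhu \cite{LZ17}, one classical point decides whether $T$ is de Rham.
\item By Guo--Yang \cite[Thm.~1.1, Thm.~7.2]{GY}, the set of all classical points decides whether $T$ is crystalline or semi-stable. So does any \emph{effective} subset, for instance the union of the residue discs of a Zariski dense set of closed points of the special fiber $X_s$.
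\end{enumerate}
Effective sets are large. Their reductions are Zariski dense in $X_s$, and this alone is not enough \cite[Ex.~7.8]{GY}. Our main result is that a criterion much closer to (I) holds: one sequence of points, on one analytic curve inside one residue disc, suffices.

\begin{definition}\label{def:arc}
An \emph{arc} is a morphism $\gamma\colon \Spf(\sO_{K_1}[[s]])\to X$ over $\sO_K$, with $K_1/K$ finite unramified. We also write $\gamma\colon\ID\to X_\eta$ for the induced map from the open unit disc. The arc is \emph{generic} if its reduction is dominant, so that $k(X_s)\subset k_1((s))$, and if for \'etale coordinates $t_1,\dots,t_d$ on $X_s$ the derivatives $dt_1/ds,\dots,dt_d/ds$ are linearly independent over the algebraic closure of $k(X_s)$ in $\overline{k_1((s))}$.
\end{definition}

Generic arcs pass through every closed point of $X_s$: lift $t_i=a_i^p+sb_i^p$, where the $a_i,b_i\in k_1[[s]]$ are algebraically independent over $k(s)$. If $d=1$, any parametrization of a residue disc is generic. For a $p$-power root of unity $\zeta$ we put
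\[
x_\zeta=\gamma(\zeta-1)\in X_\eta(K_1(\zeta)).
\]

\begin{theorem}[Pointwise criteria along a sequence]\label{thm:main}
Let $\gamma$ be a generic arc in $X$ and let $T$ be a $\IZ_p$-local system on $X_\eta$. The following are equivalent.
\begin{enumerate}[label=\upshape{(\alph*)}]
\item $T$ is crystalline (resp.\ semi-stable).
\item $T$ is crystalline (resp.\ semi-stable) at one unramified point, for instance $x_1$, and it is semi-stable at $x_\zeta$ for infinitely many $\zeta\in\mu_{p^\infty}$.
\item $T$ is crystalline (resp.\ semi-stable) at one unramified point, and $\gamma^*D_\dR(T)$ has a basis of horizontal sections on $\ID$.
\end{enumerate}
\end{theorem}

There is no restriction on $p$, on the ramification of $K$, or on the rank and the Hodge--Tate weights of $T$. For affine $X$ the size of the test set is optimal, since no finite set of points works. Neither the unramified point nor the condition on the derivatives of $\gamma$ can be omitted (Example~\ref{ex:sharp}).

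\begin{corollary}[One residue disc]\label{cor:disc}
If $T$ is crystalline (resp.\ semi-stable) at the classical points of one residue disc of $X$, then it is crystalline (resp.\ semi-stable). Over a semi-stable formal scheme, semi-stability can be tested by condition {\upshape(b)} for one generic arc in each connected component of the smooth locus.
\end{corollary}

\begin{remark}[Earlier work]
Shimizu \cite{Shi22} proved, over certain affinoids such as closed polydiscs, that a de Rham local system whose connection has a \emph{global} horizontal basis becomes semi-stable after a finite extension of $K$. Theorem~\ref{thm:conv}, which underlies (c), replaces his hypothesis by a necessary and sufficient one on any smooth $X$. Diao--Yao \cite[Thm.~1.1]{DY} showed that a local system \emph{already known to be semi-stable} is crystalline if it is so at one point; this is the last step of our proof. The relative monodromy theorems of Diao--Moon--Yao \cite{DMY} and Du \cite{Du} give semi-stability on covers of $X_\eta$. We do not use them. We do use (II) and the crystalline Riemann--Hilbert functor of \cite{GY}.
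\end{remark}

\subsection{Test sets}
A set $\sC$ of classical points \emph{tests} crystallinity on $X$ if every local system that is crystalline at the points of $\sC$ is crystalline, and similarly for semi-stability. Following \cite[Def.~6.27, Lem.~6.28]{GY}, it is \emph{dense in inertia} if every finite \'etale Galois cover of $X_\eta$ that is unramified at the points of $\sC$ extends to a finite \'etale cover of $X$. It is \emph{effective} if its preimage in $Y_\eta$ is dense in inertia whenever $Y$ is smooth over the integers of a finite extension of $K$, finite over an open subset of $X$, and \'etale over $X$ on generic fibers. We show that the covers $Y$ can be dropped, and that the remaining condition is necessary.

\begin{theorem}[Test sets]\label{thm:test}
For a set $\sC$ of classical points of $X_\eta$, the following are equivalent.
\begin{enumerate}[label=\upshape{(\alph*)}]
\item For every non-empty open $U\subset X$, the set $\sC\cap U_\eta$ tests crystallinity on $U$.
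\item For every non-empty open $U\subset X$, the set $\sC\cap U_\eta$ tests semi-stability on $U$.
\item For every non-empty open $U\subset X$, the set $\sC\cap U_\eta$ is dense in inertia.
\end{enumerate}
\end{theorem}

For unramified points the answer can be made explicit. Let $\pi$ be a uniformizer and $e$ the absolute ramification index of $K$. For an integer $1\leq m\leq e/(p-1)$ put
\[
\wp_m(y)=y^p-\pi^{m(p-1)}y\quad\text{if } m(p-1)<e,\qquad \wp_m(y)=y^p\quad\text{if } m(p-1)=e.
\]

\begin{theorem}[Unramified points]\label{thm:unram}
A set $\sC$ of unramified points satisfies the conditions of Theorem~\ref{thm:test} if and only if
\begin{enumerate}[label=\upshape{(\roman*)}]
\item its reduction is Zariski dense in $X_s$, and
\item there is no triple consisting of an integer $1\leq m\leq e/(p-1)$, a non-empty \'etale $V\to X$ and a smooth map $f\colon V\to\Gm$ that sends all points of $V(\sO_{K^\ur})$ above $\sC$ into $\wp_m(\sO_{K^\ur})$.
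\end{enumerate}
In particular, if $e<p-1$, every set of unramified points with Zariski dense reduction tests crystallinity and semi-stability.
\end{theorem}

The bound $e<p-1$ is sharp (Example~\ref{ex:unram}). Theorem~\ref{thm:test} is a Zariski local statement. Density in inertia on $X$ itself is necessary for testing on $X$ itself, and we do not know whether it is sufficient.

\subsection{Special points}
Guo and Yang ask in \cite[Rmk.~1.2]{GY} whether the special points of a Shimura variety with good reduction are effective. Let $K$ be a finite extension of a $p$-adic completion of the reflex field, and let $S$ be the analytification over $K$ of a Shimura variety of level $\sfK_p\sfK^p$. We assume that $\sfK^p$ is neat and maps into a neat compact open subgroup of the adjoint group.

\begin{theorem}[Effectivity of special points]\label{thm:special}
Suppose that $X_\eta$ is open in $S$, and that the unramified special points of $X_\eta$ have Zariski dense reduction in $X_s$. Then the special points form an effective subset of $X_\eta$.
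\end{theorem}

The hypothesis holds for the components of the $p$-adic completion of an integral canonical model at hyperspecial level, for every $p$ if the datum is of abelian type and for large $p$ in general. Indeed, the $\mu$-ordinary locus is dense, and each of its closed points has a special lift over the Witt vectors. See \cite{Wor,SZ21} for Hodge type, \cite[\S8]{BST} for exceptional data, and \cite[\S1]{MY} for the stated generality.

\subsection{Strategy of the proof}
As in \cite{GY}, a de Rham local system becomes semi-stable on a Galois cover of an open subset of $X$. The obstruction to descent is the action of an inertia group on an $F$-isocrystal. Guo and Yang kill this action by evaluating it at ramified fibers. We compute its geometric part in a second way, as the monodromy of $D_\dR(T)$ on a residue disc. A theorem of Dwork and Robba moves the horizontal sections along $\gamma$ to a generic residue disc, and this proves (c)$\Rightarrow$(a).

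For (b)$\Rightarrow$(c) we apply the same result on a large disc around a point above $\zeta-1$. Such a disc is defined over a field much smaller than $K(\zeta)$. If the connection had monodromy near $\zeta-1$, semi-stability at $x_\zeta$ would lift $\zeta-1$ to a residually inseparable cover over an almost unramified extension of $K(\zeta)$. This is incompatible with the distances between the conjugates of $\zeta$.

\subsection{Outline}
Section~\ref{sec:inertia} lists the results we use and describes the action of inertia. Section~\ref{sec:conv} relates it to the convergence of the connection. Theorem~\ref{thm:main} is proved in Section~\ref{sec:pc}, Theorems~\ref{thm:test} and~\ref{thm:unram} in Section~\ref{sec:test}, and Theorem~\ref{thm:special} in Section~\ref{sec:special}.

\subsection{Conventions}
Crystalline and semi-stable local systems are as in \cite[Def.~4.4]{GY}, and $r$ is the rank of $T$. For $F/K$ finite and $x\in X_\eta(F)$, a property of $T$ \emph{at $x$} is a property of the $\Gal_F$-representation $x^*T$. The point is \emph{unramified} if $F/K$ is. We write $I_F$ for the inertia group of a henselian field $F$, and normalize valuations by $v(p)=1$. A \emph{residue disc} is the tube of a closed point. A connection is \emph{solvable} on a rigid space if it has a basis of horizontal sections there. Until Section~\ref{sec:special}, $L$ is the completed residue field of the Shilov point of $X_\eta$; it has uniformizer $\pi$ and residue field $k(X_s)$.

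\section{Inertia and $F$-isocrystals}\label{sec:inertia}
In this section we attach to a de Rham local system a finite cover whose ramification measures the failure of semi-stability.

\subsection{Preliminaries}
We use the following known results.

\begin{theorem}\label{thm:inputs}
Let $T$ be a $\IZ_p$-local system on $X_\eta$.
\begin{enumerate}[label=\upshape{(\roman*)}]
\item \cite{LZ17} If $T$ is de Rham at one classical point, it is de Rham. Then $D_\dR(T)$ is a vector bundle of rank $r$ with integrable connection, and it commutes with pullback.
\item \cite[Thm.~1.1]{GY} $T$ is crystalline (resp.\ semi-stable) if and only if it is so at every classical point.
\item \cite[Thm.~1.1]{DLMS} Over a semi-stable formal scheme, a local system is semi-stable if and only if it is so at the Shilov points. In particular this can be checked on a dense open subset.
\item \cite{Mor14,Ohk13} If $T$ is de Rham, its restriction to $\Gal_L$ is potentially semi-stable.
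\item \cite[Thm.~1.10]{GY} A semi-stable $T$ has an $F$-isocrystal $\sE(T)$ of rank $r$ on $X_s$, with a monodromy operator that vanishes exactly when $T$ is crystalline. It is functorial in $T$ and commutes transitively with pullback to smooth formal schemes over the integers of finite extensions of $K$. For a point it is $D_\st$. Its realization on $X_\eta$ is $D_\dR(T)$, compatibly with $\sO_K$-linear pullbacks.
\end{enumerate}
\end{theorem}

A morphism of $F$-isocrystals on a connected smooth variety has constant rank. Also, $F$-isocrystals are convergent \cite{Ogu84}. Thus the realization of $\sE$ is solvable on the tube of a rational point $z$, even after extending the ground field, and its horizontal sections there are naturally the fiber $\sE_z$ with scalars extended.

A \emph{normal cover} of an affine open $U\subset X$ is a finite map $Z\to U$, \'etale on generic fibers, with $Z$ normal, flat over $\sO_K$, and with irreducible special fiber.

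\begin{theorem}\label{thm:covers}
\begin{enumerate}[label=\upshape{(\roman*)}]
\item \cite[Thm.~6.11]{GY} Passing to Shilov points identifies normal covers, up to shrinking $U$, with finite extensions of $L$.
\item \cite[Lem.~6.22, Thm.~6.31]{GY} A finite \'etale cover of $X_\eta$ extends to a finite \'etale cover of $X$ if it is unramified at the Shilov point, or if it is unramified at all classical points.
\item \cite{Epp73} Let $L'\supset K$ be complete and discretely valued, with residue field finite over $k(X_s)$ or over $k((s))$. For all sufficiently large finite Galois extensions $K'/K$, a uniformizer of $K'$ is a uniformizer of $L'K'$.
\end{enumerate}
\end{theorem}

\subsection{The action of inertia}
\begin{construction}\label{const:action}
Let $K'/K$ be finite and let $Z$ be connected and smooth over $\sO_{K'}$. Let $T$ be a local system on a rigid space $V$ over $K$, and let $Z_\eta\to V$ be a map along which $T$ becomes semi-stable. Put $\sE=\sE(T|_{Z_\eta})$. By Theorem~\ref{thm:inputs}(v), $\sE$ is equivariant for the $\sO_{K'}$-semi-linear automorphisms $g$ of $Z$ over $V$. If $g$ fixes a geometric point $z$ of $Z_s$, it acts linearly on $\sE_z$ and commutes with Frobenius. The same theorem computes this action in two cases.
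\begin{enumerate}[label=\upshape{(\Alph*)}]
\item If $g$ is $\sO_{K'}$-linear, then after extension of scalars it is the action of $g$ on the horizontal sections of $D_\dR(T)$ over the tube of $z$.
\item Let $F'/F$ be finite Galois, and let $\tilde z\in Z(\sO_{F'})$ reduce to $z$ and lie above $x\in V(F)$. If $g\tilde z=\sigma\tilde z$ for some $\sigma$ in the inertia group of $F'/F$, then the action of $g$ corresponds to that of $\sigma$ on $D_{\st,F'}(x^*T)$.
\end{enumerate}
\end{construction}

\begin{definition}
A \emph{good cover} for $T$ is a finite map $Z\to U$ to a non-empty open subset of $X$ with the following properties: $Z$ is connected and smooth over $\sO_{K'}$ for a finite Galois extension $K'/K$; the map $Z_\eta\to U_\eta$ is \'etale and Galois, with group $G$; the pullback of $T$ is semi-stable; and the kernel $I$ of the action of $G$ on $Z_s$ is the stabilizer of every geometric point of $Z_s$. We then have two normal subgroups of $G$,
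\[
P=\ker\bigl(I\to\Gal(K'/K)\bigr),\qquad N=\ker\bigl(I\to \mathrm{Aut}(\sE(T|_{Z_\eta}))\bigr).
\]
\end{definition}

\begin{lemma}\label{lem:good}
A de Rham local system has a good cover such that $U$ is affine and $Z/H$ is smooth over $\sO_{K'}$ for every subgroup $H\subset P$.
\end{lemma}
\begin{proof}
Choose a finite Galois extension $L'/L$ over which $T$ is semi-stable. By Theorem~\ref{thm:covers}(iii) we may assume that $L'$ contains a finite Galois extension $K'/K$ with the same uniformizer. Let $Z\to U$ be the corresponding normal cover. The special fibers of $Z$ and of the $Z/H$ over $\sO_{K'}$ are generically reduced, hence generically smooth. The group $G/I$ acts faithfully on $Z_s$, hence freely on a dense open subset. Now shrink $U$ and apply Theorem~\ref{thm:inputs}(iii).
\end{proof}

The next statement refines the descent arguments of \cite[\S7.2]{GY} by treating the whole Galois group at once.

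\begin{proposition}\label{prop:NOS}
Let $Z\to U$ be a good cover and let $x\in U_\eta(F)$, with $F/K$ finite. Then $T$ is semi-stable at $x$ if and only if the image of $I_F$ in $G$ lies in $N$, that is, if and only if $Z_\eta/N\to U_\eta$ is unramified at $x$.
\end{proposition}
\begin{proof}
Lift $x$ to $\tilde z\in Z(\sO_{F'})$ with $F'/F$ finite Galois. The image of $I_F$ in $G$ fixes the geometric point $z$ to which $\tilde z$ reduces, so it lies in $I$. The representation $x^*T$ is semi-stable over $F'$, and it is semi-stable over $F$ exactly when $I_F$ acts trivially on $D_{\st,F'}(x^*T)$. By (B) this means that the image of $I_F$ acts trivially on $\sE_z$. An automorphism of $\sE$ that is trivial on one fiber is trivial.
\end{proof}

\begin{corollary}\label{cor:descent}
\begin{enumerate}[label=\upshape{(\roman*)}]
\item If $P\subset N$ for some good cover, then $T$ is semi-stable over $X_{\sO_{K'}}$.
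\item If $T$ becomes semi-stable after a finite extension of $K$ and is semi-stable at an unramified point, then it is semi-stable \upshape{(cf.\ \cite[Thm.~7.7]{GY})}.
\item \itshape If $T$ is semi-stable, and crystalline at one classical point, then it is crystalline \upshape{(cf.\ \cite[Thm.~1.1]{DY})}.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) If $F\supset K'$, the image of $I_F$ lies in $P$. So $T$ is semi-stable at every classical point of $U_{\eta,K'}$, and we apply Theorem~\ref{thm:inputs}(ii),(iii).

(ii) For suitable $K'$, a connected component of $X_{\sO_{K'}}$ is a good cover of all of $X$, and $I$ is the inertia group of $K'/K$. The inertia group of an unramified point surjects onto $I$. Hence $N=I$, and $T$ is semi-stable at every classical point.

(iii) The monodromy operator on $\sE(T)$ vanishes on one fiber, hence everywhere.
\end{proof}

\section{Convergence of the connection}\label{sec:conv}
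Here we show that the condition $P\subset N$ can be read off from one ordinary differential equation.

\subsection{Radii of convergence}
Let $\sA^\dagger$ be the field of Laurent series in $s$ over $K$ that converge and are bounded on some annulus $\rho<|s|<1$. It is henselian for the Gauss norm $|\cdot|_1$ and has residue field $k((s))$ \cite[\S15.1]{Ked10}. Let $\sA$ be its completion. Each $f\in\sA^\dagger$ satisfies $|f(b)|\to|f|_1$ for $b\in\overline K$ with $|b|\to1^-$. If $|f|_1=1$ and the reduction of $f$ has $s$-adic order $j$, then $|f(b)|=|b|^j$ for $|b|$ near $1$.

Let $M$ be a differential module of rank $r$ over $\sA^\dagger$. Fix a basis, let $\Theta_n$ be the matrix of $\nabla_{d/ds}^n/n!$, and put
\[
R(M)=\min\bigl(1,\ \liminf_n|\Theta_n|_1^{-1/n}\bigr).
\]
For $|b|$ near $1$, let $R(M,b)\leq|b|$ be the radius of the largest open disc around $b$, inside the annulus, on which $M$ is solvable. Solvability on such a disc is equivalent to the convergence of $\sum_n\Theta_n(b)(s-b)^n$. The following lemma is a form of the continuity theorem of Christol--Dwork \cite{CD94}.

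\begin{lemma}\label{lem:radius}
We have $R(M,b)\to R(M)$ as $|b|\to1^-$. If $M$ is defined over $\sO_K[[s]][1/p]$, then it is solvable on $\ID$ if and only if $R(M)=1$.
\end{lemma}
\begin{proof}
Suppose that $M$ is solvable on the open disc of radius $\lambda\leq 1$ around $b$, and that $\Theta_1$ is bounded there by $C\geq1$. The theorem of Dwork--Robba (\cite{DR80}, \cite[Ch.~18]{Ked10}) states that
\[
|\Theta_n(b)|\lambda^n\leq (nC)^{r-1}\qquad(n\geq1).
\]
We can choose $C$ independent of $b$. If this holds for a sequence with $|b|\to1$, then $|\Theta_n|_1\lambda^n\leq(nC)^{r-1}$. Thus $\limsup R(M,b)\leq R(M)$.

Conversely let $\lambda<\lambda'<R(M)$, so that $|\Theta_i|_1<C'\lambda'^{-i}$ for some $C'$ and all $i$. Put $\omega=\lim|n!|^{1/n}$, and fix $n$ with $(C'|n!|)^{1/n}/\lambda'<\omega/\lambda$. By the Leibniz rule, the operator norm of $\nabla^n/n!$ for the $\rho$-Gauss norm is at most $\max_{i\leq n}|\Theta_i|_\rho\,\rho^{i-n}$. This is at most $C'\lambda'^{-n}$ for $\rho$ near $1$. For such $\rho$ the spectral radius of $\nabla$ is less than $\omega/\lambda$, so $|\Theta_i|_\rho\lambda^i\to0$. Hence $R(M,b)\geq\lambda$ when $|b|$ is near $1$.

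Finally, $\sO_K[[s]][1/p]$ is a principal ideal domain, so we may take a basis defined over it. If $R(M)=1$, then $M$ is solvable on $\ID$ because $|\Theta_n(0)|\leq|\Theta_n|_1$. If $M$ is solvable on $\ID$, then $R(M,b)=|b|\to 1$.
\end{proof}

Let $\Omega\supset\sA$ be a complete discretely valued field with algebraically closed residue field. Taylor expansion is a ring homomorphism
\[
\tau\colon\sO_\sA\to\sO_\Omega[[s']],\qquad f\mapsto\sum_n\frac{f^{(n)}}{n!}s'^n .
\]
By definition, $R(M)=1$ if and only if $\tau^*M$ is solvable on the open unit disc $\ID_\Omega$.

\subsection{The convergence criterion}
\begin{theorem}\label{thm:conv}
For a de Rham local system $T$ on $X_\eta$, the following are equivalent.
\begin{enumerate}[label=\upshape{(\alph*)}]
\item $T$ becomes semi-stable after a finite extension of $K$.
\item $D_\dR(T)$ is solvable on every residue disc.
\item $\gamma^*D_\dR(T)$ is solvable on $\ID$ for some generic arc $\gamma$.
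\end{enumerate}
\end{theorem}
\begin{proof}
Theorem~\ref{thm:inputs}(v) and Galois descent of horizontal sections give (a)$\Rightarrow$(b), and (b)$\Rightarrow$(c) is clear. Assume (c). Take a good cover $Z\to U$ as in Lemma~\ref{lem:good}, corresponding to $L'/L$. By Corollary~\ref{cor:descent}(i) it suffices to prove $P\subset N$.

Form $\sA$ over $K_1$. As the reduction of $\gamma$ is dominant, $\gamma$ induces an embedding $L\to\sA$. Choose $\Omega$ as above, containing a compositum $\sA L'$. The composite $\sO(U)\to\sO_\sA\xrightarrow{\tau}\sO_\Omega[[s']]$ defines a map $\gamma'\colon\ID_\Omega\to U_{\eta,\Omega}$. By Lemma~\ref{lem:radius}, $\gamma'^*D_\dR(T)$ is solvable. The image of $\gamma'$ lies in the tube $]u[$ of a geometric generic point $u$ of $U_s$, and the reduction of $\gamma'$ has tangent vector $(dt_i/ds)_i$ at $u$.

The inclusion $L'\subset\Omega$ lifts $\gamma'(0)$ to a point $\tilde z$ of $Z\widehat\otimes_{\sO_{K'}}\sO_\Omega$. Let $z$ be its reduction. The map of tubes $]z[\ \to\ ]u[$ is a $P$-torsor. Pull it back to $\ID_\Omega$, let $D'$ be the connected component through $\tilde z$, and let $P'\subset P$ be the stabilizer of $D'$. The horizontal sections of $D_\dR(T)$ on $D'$ form an $\Omega$-vector space of dimension at most $r$. The $r$-dimensional spaces of horizontal sections on $\ID_\Omega$ and on $]z[$ both inject into it, so all three coincide. The group $P'$ acts trivially on the sections coming from $\ID_\Omega$. By (A) it acts trivially on $\sE_z$. Therefore $P'\subset N$.

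Put $Y=Z/(P\cap N)$, which is smooth over $\sO_{K'}$. Since $D'/P'=\ID_\Omega$, the map $\gamma'$ lifts to $Y_\eta$. Functions on $Y$ are bounded by $1$, so the lift is a homomorphism $\sO(Y)\to\sO_\Omega[[s']]$. Reducing it, we see that $(dt_i/ds)_i$ lies in the image of the tangent map of $Y_s\to U_s$ at a geometric generic point. This image is a linear subspace defined over the finite extension $k(Y_s)$ of $k(X_s)$. As $\gamma$ is generic, it is the whole tangent space. Hence $Y\to U_{\sO_{K'}}$ is \'etale at the generic point of $Y_s$. The group $P/(P\cap N)$ acts faithfully on $Y$ over $U_{\sO_{K'}}$ and trivially on $Y_s$, so it is trivial.
\end{proof}

\section{Pointwise criteria}\label{sec:pc}
In this section we deduce solvability along an arc from semi-stability at the points $x_\zeta$, and prove Theorem~\ref{thm:main}.

\subsection{Two lemmas on ramification}
In this subsection $k$ is algebraically closed. Put $C_n=W(k)[1/p](\mu_{p^n})$. We need a version of Tate's estimate of the different \cite[\S3]{Tat67} that is uniform in the base field.

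\begin{lemma}\label{lem:tate}
Given $m\geq1$ and $0<\epsilon<1$, there is an integer $c\geq1$ with the following property. Let $\zeta$ have order $p^n$ with $n>c$, and let $E/C_{n-c}$ have degree at most $m$. Then some $\sigma\in\Gal_E$ satisfies
\[
v(\sigma\zeta-\zeta)=\frac1{p-1},\qquad v(\sigma w-w)\geq\frac{1-\epsilon}{p-1}\quad\text{for all } w\in\sO_{E(\zeta)}.
\]
\end{lemma}
\begin{proof}
Put $j=n-c$ and $e_i=p^{i-1}(p-1)$. Replacing $m$ by $m!$, we may assume that $E/C_j$ is Galois. We use the standard facts of \cite[Ch.~III, IV]{Ser79}. For a Galois extension with group $\Gamma$, the valuation of the different $\fD$, normalized for the base field, is $\int_{-1}^\infty(1-1/|\Gamma^t|)\,dt$. So it lies between $(u+1)/2$ and $u+1$, where $u$ is the largest upper break.

We have $e_jv(\fD_{E/C_j})\leq1+e_j\log_pm$. Hence the upper breaks of $E/C_j$ are at most $he_j$, where $h$ is any integer $\geq1+2\log_pm$. The Herbrand function $\psi_i$ of $C_i/C_0$ takes the value $p^t-1$ at integers $0\leq t\leq i$ and has slope $e_i$ afterwards. Thus $\psi_j(j+h)\geq he_j$, and the ramification group $\Gal_{C_0}^t$ fixes $E$ for $t>j+h$. For $i\geq j+h$, the upper breaks of $EC_i/C_i$ are therefore at most $\psi_i(j+h)=p^{j+h}-1$. This gives
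\[
\delta_i:=v(\fD_{EC_i/C_i})\leq p^{j+h}/e_i\leq p^{j+h+1-i}.
\]
Choose $c$ with $p^{h+2-c}\leq\epsilon$. Then $\delta_{n-1}\leq\epsilon$. Since $v(\fD_{C_n/C_{n-1}})=1$, we get
\[
v(\fD_{EC_n/EC_{n-1}})=1+\delta_n-\delta_{n-1}\geq1-\epsilon>0.
\]
So $EC_n/EC_{n-1}$ is cyclic of degree $p$. For a generator $\sigma$ and a uniformizer $\varpi$ of $EC_n$, the left side equals $(p-1)v(\sigma\varpi-\varpi)$. Also $\sigma\zeta/\zeta$ has order $p$. Both assertions follow.
\end{proof}

The next lemma is standard. We include the proof because the residue extension may be inseparable.

\begin{lemma}\label{lem:annulus}
Let $\sA'/\sA$ be an extension of degree $m$ in which $\pi$ remains a uniformizer. For $\rho$ near $1$, it comes from a finite \'etale cover $A'$ of $A=\{\rho<|s|<1\}$, and $A'$ is an annulus $\{\rho^{1/m}<|w|<1\}$. The cover is given by a Laurent series $s=\psi(w)$ over $\sO_K$, whose reduction has $w$-adic order $m$ and defines the residue extension $k((w))/k((s))$. If that extension is inseparable, then $\psi'\equiv0\pmod\pi$.
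\end{lemma}
\begin{proof}
As $\sA^\dagger$ is henselian, $\sA'$ is the completion of an extension of $\sA^\dagger$ of degree $m$, which spreads out to a cover $A'$. Let $w$ be an element of that extension lifting a uniformizer of its residue field. Its minimal polynomial $\Phi=W^m+\sum_{i<m}a_i(s)W^i$ reduces to an Eisenstein polynomial over $k[[s]]$. For $\rho$ near $1$, we thus have $|a_i(s)|\leq|s|$ and $|a_0(s)-\alpha s|<|s|$ on $A$, for some $\alpha\in\sO_K^\times$. The Newton polygon in $W$ gives $|w|^m=|s|$ on $A'$. For fixed $w$, the function $\Phi$ differs from $w^m+\alpha s$ by less than $|s|$, so it has exactly one zero in $A$, and this zero is simple. Hence $w$ identifies $A'$ with the stated annulus. The limit of the Gauss norms in $w$ extends $|\cdot|_1$, so it is the norm of $\sA'$. This gives the assertions on $\psi$, since $k((w))/k((s))$ is inseparable exactly when $ds/dw=0$.
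\end{proof}

\subsection{Cyclotomic points}
\begin{proposition}\label{prop:cyclo}
Let $T$ be de Rham and let $\gamma$ be a generic arc. If $T$ is semi-stable at $x_\zeta$ for infinitely many $\zeta\in\mu_{p^\infty}$, then $M=\gamma^*D_\dR(T)$ is solvable on $\ID$.
\end{proposition}
\begin{proof}
We prove that $R(M)=1$.

\textbf{Step 1: an annulus on which the radius is $1$.}
We may replace the ground field of $\ID$ by a finite extension of $\widehat{K^\ur}$, which we call $K$ again. Let $Z\to U$ be a good cover, corresponding to $L'/L$. Embed $L$ in $\sA$ by $\gamma$ and put $\sA'=\sA L'$. After enlarging $K$, Theorem~\ref{thm:covers}(iii) lets us assume that $\pi$ is a uniformizer of $\sA'$. Let $\Gamma=\Gal(\sA'/\sA)$, let $m$ be its order, and let $\Gamma_0$ be the subgroup acting trivially on the residue field. Lemma~\ref{lem:annulus} gives a $\Gamma$-cover of annuli $\psi\colon A'\to A$, and it applies to each of the finitely many intermediate covers as well.

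Taylor expansion in $w$ gives a homomorphism $\sO(Z)\to\sO_{\sA'}\to\sO_\Omega[[w']]$. It maps $\ID_\Omega$ into the tube of a geometric point of $Z_s$, where $D_\dR(T)$ is solvable. Hence $R(\psi^*M)=1$.

\textbf{Step 2: constants.}
Consider a finite group of automorphisms of an $r$-dimensional $\varphi$-module over $C_0$. The characteristic polynomials of its elements are Frobenius invariant, so their roots are roots of unity of degree at most $r$ over $\IQ_p$. There are finitely many of these. So the exponent of the group is bounded, and by Burnside's theorem its order is at most a constant $\beta=\beta(p,r)$.

Fix $0<\epsilon<\min(v(\pi),1/2)$, and let $c$ be given by Lemma~\ref{lem:tate} for the degree bound $m\beta[K:C_0]$. Fix any $\lambda\in|\overline K^\times|$ with
\[
|\zeta_{p^c}-1|<\lambda^m<1 .
\]
Let $\zeta$ have order $p^n$, with $T$ semi-stable at $x_\zeta$, and put $b=\zeta-1$. We claim that $R(M,b)\geq\lambda^m$ when $n$ is large. Since $\lambda$ can be taken arbitrarily close to $1$, Lemma~\ref{lem:radius} then finishes the proof.

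\textbf{Step 3: a disc with a small field of definition.}
Choose $w_0\in A'(\overline K)$ above $b$. Let $B'$ be the open disc of radius $\lambda$ around $w_0$, and let $\Delta\subset\Gamma$ be its stabilizer. The elements of $\Gamma$ are automorphisms of $A'$ preserving $|w|$, so they permute the discs of radius $\lambda$. For large $n$ the following hold.
\begin{itemize}
\item $\psi^*M$ is solvable on $B'$, by Step 1 and Lemma~\ref{lem:radius}.
\item $\Delta\subset\Gamma_0$. Indeed, for $g\notin\Gamma_0$ the series $g(w)-w$ has Gauss norm $1$, so $|gw_0-w_0|\to1$.
\item $B=\psi(B')=B'/\Delta$ is an open disc around $b$ of radius at least $\lambda^m$. Indeed, the reduction of $\psi^{(m)}/m!$ has $w$-adic order $0$, so $|\psi^{(m)}(w_0)/m!|=1$.
\end{itemize}
The absolute Galois group of $K(\zeta^{p^c})$ moves $b$ by at most $|\zeta_{p^c}-1|$. Hence it preserves $B$ and permutes the discs $gB'$ for $g\in\Gamma$. So $B'$ is stable under $\Gal_{F_1}$ for an extension $F_1/K(\zeta^{p^c})$ of degree at most $m$.

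Let $F_2/F_1$ be a finite Galois extension containing $w_0$ and an element of absolute value $\lambda$. Over $F_2$, the closed disc of radius $\lambda$ around $w_0$ has a smooth model $\mathcal B\simeq\widehat{\mathbb A}^1$, and $B'$ is the residue disc of its origin $o$. By Theorem~\ref{thm:conv} applied to $\mathcal B$, we can enlarge $F_2$ so that the pullback of $T$ is semi-stable over $\mathcal B$. Let $\sE$ be its $F$-isocrystal. The group $\Delta\times\Gal(F_2/F_1)$ acts on $\mathcal B$ over $\ID$ and fixes $o$. By Construction~\ref{const:action} it acts on the $\varphi$-module $\sE_o$. Let $\Delta_1$ and $\Gal(F_2/E)$ be the kernels of the actions of the two factors. Then $[E:F_1]\leq\beta$, so that
\[
[E:C_{n-c}]\leq m\beta[K:C_0].
\]

\textbf{Step 4: using semi-stability at $x_\zeta$.}
Let $\sigma\in\Gal(F_2/E(\zeta))$. The point $\sigma w_0$ lies in $B'$ and above $b$, so $\sigma w_0=gw_0$ for some $g\in\Delta$. By (B), the pair $(g,\sigma)$ acts on $\sE_o$ as $\sigma$ acts on $D_{\st,F_2}(x_\zeta^*T)$, which is trivially. Since $(1,\sigma)$ also acts trivially, $g\in\Delta_1$. Consequently the image $w_1$ of $w_0$ in the annulus $A'/\Delta_1$ is defined over $E(\zeta)$.

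Suppose that $\Delta_1\neq\Delta$. Then $\Delta_1$ is a proper subgroup of $\Gamma_0$, so the cover $\psi_1\colon A'/\Delta_1\to A$ has inseparable residue extension. Thus $\psi_1'\equiv0\pmod\pi$. Now take $\sigma\in\Gal_E$ as in Lemma~\ref{lem:tate}, and put $\theta=(1-\epsilon)/(p-1)$. Then
\[
\sigma\zeta-\zeta=\psi_1(\sigma w_1)-\psi_1(w_1)=\sum_{j\geq1}\frac{\psi_1^{(j)}(w_1)}{j!}(\sigma w_1-w_1)^j .
\]
The $j$-th coefficient has absolute value at most $|w_1|^{-j}$, because $|\psi_1|\leq1$. As $n\to\infty$ we have $v(w_1)\to0$ and $v(\psi_1'(w_1))\geq v(\pi)-o(1)$, uniformly in the finitely many possible $\Delta_1$. Hence
\[
\frac1{p-1}\geq\min\bigl(v(\pi)+\theta,\ 2\theta\bigr)-o(1).
\]
By the choice of $\epsilon$, this is false for large $n$.

So $\Delta$ acts trivially on $\sE_o$. By (A) it acts trivially on the horizontal sections of $\psi^*M$ over $B'$. These sections descend to $B$, which proves the claim.
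\end{proof}

\subsection{Proof of the criteria}
\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:disc}]
Theorem~\ref{thm:inputs}(ii) gives (a)$\Rightarrow$(b). Under (b) or (c), $T$ is de Rham by Theorem~\ref{thm:inputs}(i). So (b)$\Rightarrow$(c) is Proposition~\ref{prop:cyclo}, and (c)$\Rightarrow$(a) follows from Theorem~\ref{thm:conv} and Corollary~\ref{cor:descent}(ii),(iii). The first assertion of the corollary holds because every residue disc contains a generic arc. The second follows from Theorem~\ref{thm:inputs}(iii), as the smooth locus is dense.
\end{proof}

\begin{example}\label{ex:sharp}
Recall that a representation with finite image is crystalline if and only if it is semi-stable, if and only if it is unramified. For a finite \'etale cover $f$, the local system $f_*\IZ_p$ is therefore crystalline, or semi-stable, exactly at the points where $f$ is unramified.
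\begin{enumerate}[label=\upshape{(\roman*)}]
\item Let $X$ be affine. Let $\sC$ be a finite set, or a set of unramified points whose reduction is not dense. There is $h\in\sO(X)$, non-zero modulo $\pi$, with $|h|\leq|\pi|$ on $\sC$. The cover $z^p-z=h/\pi$ of $X_\eta$ is \'etale, since $|pz^{p-1}|<1$. It is unramified at $\sC$, and it is ramified at the unramified points where $|h|=1$. So $\sC$ tests neither property.
\item For large $n$, the constant cover given by $K(\mu_{p^n})$ is ramified at $x_1$, but it is unramified at all but finitely many $x_\zeta$.
\item Suppose $\mu_p\subset K$. Let $g\in1+s\sO_K[[s]]$ have reduction transcendental over $k(s)$. The arc $(1+s,g^p)$ in $\Gm^2$ has dominant reduction, and the ramified cover $y^p=t_2$ splits along it.
\end{enumerate}
\end{example}

\section{Test sets}\label{sec:test}

\subsection{Density in inertia}
\begin{proof}[Proof of Theorem~\ref{thm:test}]
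Assume (a) or (b), and let $f$ be a finite \'etale Galois cover of $U_\eta$ that is unramified at $\sC\cap U_\eta$. Then $f_*\IZ_p$ is semi-stable. So $f$ is unramified at all classical points, and it extends over $U$ by Theorem~\ref{thm:covers}(ii).

Assume (c), and let $T$ be a local system on $U_\eta$ that is semi-stable at $\sC\cap U_\eta$. This set is non-empty, because ramified constant covers exist. So $T$ is de Rham and has a good cover $Z\to U'$ with $U'\subset U$. By Proposition~\ref{prop:NOS}, the cover $Z_\eta/N$ is unramified at $\sC\cap U'_\eta$. By (c) it is unramified at all classical points of $U'_\eta$, so $T$ is semi-stable at all of them. Theorem~\ref{thm:inputs}(ii),(iii) give (b), and Corollary~\ref{cor:descent}(iii) gives (a).
\end{proof}

\subsection{Unramified points}
We need a normal form for extensions of degree $p$, of the kind introduced by MacKenzie--Whaples \cite{MW56}.

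\begin{lemma}\label{lem:AS}
Let $L_1/L_0$ be a cyclic extension of degree $p$ of complete discretely valued fields over $K$. Suppose that both have uniformizer $\pi$ and that the residue extension $\kappa_1/\kappa_0$ is inseparable. If $p-1$ divides $e$, suppose also that $\mu_p\subset L_0$. Then there are an integer $1\leq m\leq e/(p-1)$ and a unit $y\in\sO_{L_1}$ with $\bar y\notin\kappa_0$ and $\wp_m(y)\in L_0$.
\end{lemma}
\begin{proof}
Write $\ord$ for the $\pi$-adic valuation and $\sigma$ for a generator of the Galois group. We have $\sO_{L_1}=\sO_{L_0}[y_0]$ for any $y_0$ with $\bar y_0\notin\kappa_0$. Put $m=\ord(\sigma y_0-y_0)\geq1$. The different is $\pi^{m(p-1)}$, so $\mathrm{Tr}(\sO_{L_1})=\pi^{m(p-1)}\sO_{L_0}$. This ideal contains $p$, whence $m(p-1)\leq e$. The operator $(\sigma-1)/\pi^m$ preserves $\sO_{L_1}$ and induces a derivation of $\kappa_1$ with kernel $\kappa_0$. Splitting off the constant term in the basis $1,y_0,\dots,y_0^{p-1}$, we can therefore write each $w\in L_1$ as
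\begin{equation}\label{eq:split}
w=a+b,\qquad a\in L_0,\qquad \ord(b)=\ord(\sigma w-w)-m.
\end{equation}
Moreover, a unit $y$ with $\ord(\sigma y-y)=m$ satisfies $\bar y\notin\kappa_0$.

If $m(p-1)=e$, take a unit $y$ with $\sigma y=\zeta_py$. Assume now that $m(p-1)<e$. Choose $t$ of trace $1$ with $\ord(t)\geq-m(p-1)$. Then $z=-\sum_{i=0}^{p-1}i\,\sigma^i(t)$ satisfies $\sigma z-z=1-pt$. By \eqref{eq:split} we may subtract an element of $L_0$ and arrange
\begin{equation}\label{eq:adm}
\ord(z)=-m,\qquad\sigma z-z\equiv1\pmod\pi .
\end{equation}
For any such $z$, put $w=z^p-z$ and $n=\ord(\sigma w-w)$. The binomial formula gives $n\geq1$. If $n$ is finite, write $w=a+b$ as in \eqref{eq:split}. Then $z'=z+b$ satisfies \eqref{eq:adm}, and
\[
z'^p-z'=a+b^p+c,\qquad c=\sum_{0<i<p}\binom pi z^{p-i}b^i .
\]
Here $\ord(c)\geq e-mp+n$, so $\ord(\sigma c-c)\geq e-m(p-1)+n>n$. Expanding $(b+(\sigma b-b))^p$ gives $\ord(\sigma b^p-b^p)\geq pn>n$. Thus replacing $z$ by $z'$ increases $n$. The process converges to some $z$ satisfying \eqref{eq:adm} with $z^p-z\in L_0$. Take $y=\pi^mz$.
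\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unram}]
Suppose that (i) holds and that condition (c) of Theorem~\ref{thm:test} fails. By Theorem~\ref{thm:covers}(i),(ii), there is a normal cover $Y\to U$, unramified at $\sC\cap U_\eta$, that corresponds to a ramified Galois extension $L'/L$. After shrinking, $\pi=u\varpi^n$ on $Y$, where $u$ is a unit and $\varpi$ is a uniformizer of $L'$. By (i), $Y$ still has an unramified point, and evaluating there gives $n=1$. So the order of the inertia group of $L'/L$ is the inseparable degree of the residue extension, a non-trivial power of $p$.

Let $L_0$ be the maximal unramified subextension of $L'/L$, and let $L_1/L_0$ be a cyclic subextension of degree $p$. If $p-1$ divides $e$, then $K(\mu_p)/K$ is unramified, and we adjoin $\mu_p$ to $L'$ beforehand. Lemma~\ref{lem:AS} gives $L_1=L_0(y)$ with $\wp_m(y)=f\in L_0$. Here $\bar f=\bar y^p$ is not a $p$-th power in the residue field of $L_0$, so $d\bar f\neq0$. After shrinking $U$, the field $L_0$ corresponds to a finite \'etale $V\to U$. By Krasner's lemma and further shrinking, we may assume that $f$ is a smooth map $V\to\Gm$ and that $Y$ dominates the cover $\wp_m(y)=f$. This cover then splits at the $K^\ur$-points above $\sC$, so (ii) fails.

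Conversely, (c) implies (i) because $\sC$ meets every $U_\eta$. Suppose that a triple $(m,V,f)$ as in (ii) exists. Shrink so that $V$ is connected and finite over an open $U\subset X$. Let $Y\to V$ be defined by $\wp_m(y)=f$. Then $Y$ is smooth over $\sO_K$, and $Y_s\to V_s$ is inseparable. The map $Y_\eta\to V_\eta$ is \'etale since $|\wp_m'(y)|=|\pi|^{m(p-1)}$. For a unit $y\in\sO_{K^\ur}$ we have
\[
\pi^{-mp}\bigl(\wp_m(y+\pi^mz)-\wp_m(y)\bigr)\equiv z^p-\alpha z\pmod\pi
\]
with $\alpha$ a unit. By Hensel's lemma, a fiber of $Y_\eta\to V_\eta$ with one $K^\ur$-point splits over $K^\ur$. So the Galois closure of $Y_\eta\to U_\eta$ is unramified at $\sC\cap U_\eta$ but ramified at the Shilov point, and (c) fails.
\end{proof}

\begin{example}\label{ex:unram}
\begin{enumerate}[label=\upshape{(\roman*)}]
\item If $e\geq p-1$, the set $\wp_1(\sO_{K^\ur}^\times)$ in $\Gm$ has dense reduction and does not test crystallinity, by the last paragraph of the proof.
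\item For $K=\IQ_p$ and $p$ odd, the roots of unity of order prime to $p$ test crystallinity on $\Gm$. They are not effective, as the cover $y^p=t$ over $\IQ_p(\mu_p)$ shows.
\item For any $e$, it suffices to take $d+1$ points over $K^\ur$, affinely independent modulo $\pi^2$, above each point of a Zariski dense subset of $X_s(\bar k)$. Indeed, two values of $\wp_m$ that agree modulo $\pi$ agree modulo $\pi^2$. So a function $f$ as in Theorem~\ref{thm:unram}(ii) would have $d\bar f=0$ at some point.
\end{enumerate}
\end{example}

\section{Special points}\label{sec:special}
We deduce Theorem~\ref{thm:special} from a stronger statement of Chebotarev type: every element of the inertia group of the Shilov point is a limit of inertia elements of special points.

\subsection{Limits of classical points}
Let $V$ be a rigid space over $K$, viewed as an adic space, and let $\sC$ be a set of classical points. Let $\xi\in V$ be a point whose completed residue field $L$ is discretely valued.

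\begin{definition}
An element $\sigma\in I_L$ is \emph{approximated by $\sC$} if the following holds for every affinoid neighborhood $W$ of $\xi$ and every torsor over $W$ under a finite group $\Gamma$: the image of $\sigma$ in $\Gamma$ is conjugate to an element of the inertia group of a point of $\sC\cap W$. The approximated elements form a closed subset of $I_L$. We call $\sC$ \emph{full at $\xi$} if this subset is all of $I_L$.
\end{definition}

\begin{lemma}\label{lem:full}
If $\sC$ is full at $\xi$ and $f\colon V'\to V$ is finite \'etale, then $f^{-1}(\sC)$ is full at each point $\xi'$ above $\xi$. A subset of $X_\eta$ that is full at the Shilov point is effective.
\end{lemma}
\begin{proof}
Any neighborhood of $\xi'$ contains the component $W'\ni\xi'$ of $f^{-1}(W)$, for a small connected affinoid neighborhood $W$ of $\xi$. A given torsor over $W'$ is trivialized by a connected cover $Y\to W'$ that is Galois over $W$. An inertia element at $\xi'$ gives some $g\in\Gal(Y/W')$. By hypothesis, $g$ lies in the inertia group, relative to $W$, of a point of $Y$ above $\sC$. It then lies in the inertia group of that point relative to $W'$. This is the first assertion.

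Now let $Y$ be as in the definition of effective sets. By the first assertion, a Galois cover of $Y_\eta$ that is unramified above $\sC$ is unramified at the Shilov points. It extends over $Y$ by Theorem~\ref{thm:covers}(ii).
\end{proof}

Fix a non-principal ultrafilter on $\mathbb N$. The phrases ``almost all'' and ``limit'' refer to it. For a finite extension $E/K^\ur$, let $E^*$ be the ring of bounded sequences in $E$ modulo those with limit $0$. It is a complete discretely valued field with the same uniformizer as $E$. Its residue field is an ultrapower of $\bar k$, hence algebraically closed. Put $\sK=(K^\ur)^*$ and $\sK_\infty=\bigcup_EE^*=\sK\otimes_{K^\ur}\overline K$. The group $\Gal_K$ acts on $\sK_\infty$ termwise, and $I_K=\Gal(\sK_\infty/\sK)$.

A sequence $x_i\in V(E)$ contained in a quasi-compact open subset has a limit $x_\infty\in V(E^*)$, given by $f(x_\infty)=(f(x_i))_i$. Let $\xi$ be its image in $V$. Since the valuation of $E$ is discrete, every rational neighborhood of $\xi$ contains almost all $x_i$.

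\begin{lemma}\label{lem:limit}
If the $x_i$ lie above $\sC$, the image of $\Gal_{E^*}\to I_L$ is approximated by $\sC$.
\end{lemma}
\begin{proof}
Let $Y\to W$ be a $\Gamma$-torsor near $\xi$. For almost all $i$, the image of $\Gal_E\to\Gamma$ at $x_i$ is conjugate to one subgroup $\Gamma'$. These $x_i$ lift to $E$-points of $Y/\Gamma'$. Hence $x_\infty$ lifts to an $E^*$-point of $Y/\Gamma'$, and the image of $\Gal_{E^*}$ is conjugate into $\Gamma'$. Finally, $\Gal_E$ lies in the inertia group of $x_i$.
\end{proof}

\subsection{Proof of the effectivity}
The model for the argument is the ordinary locus of a modular curve. There a Hecke operator lifts Frobenius, and the Hecke translates of a canonical lift are the torsion points of a Serre--Tate torus. We recover the structure we need from the reciprocity law.

\begin{proof}[Proof of Theorem~\ref{thm:special}]
As $k$ is finite, we can choose special points $x_i\in X_\eta(K^\ur)$, lying over one affine open subset, such that each proper closed subset of $X_s$ contains only finitely many of their reductions. Their limit lies over the Shilov point. The map from $S$ to a Shimura variety of the adjoint datum is finite \'etale, and a point is special if and only if its image is. So we change notation: $S$ belongs to an adjoint datum $(\bG,\mathcal D)$, the $x_i$ are the images of the chosen points, and $\xi$ is the image of the Shilov point. By Lemma~\ref{lem:full} it suffices to show that the special points are full at $\xi$.

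Let $\widetilde S$ be the tower over $S$ obtained by shrinking $\sfK_p$. It is a $\sfK_p$-torsor with a right action of $\bG(\IQ_p)$. Fix an identification $\overline K\simeq\mathbb C$ over the reflex field, so that $\widetilde S(\overline K)=\bG(\IQ)\backslash\mathcal D\times\bG(\mathbb A_f)/\sfK^p$.

\textbf{Step 1: a common reciprocity map.}
Choose a finite extension $F/K$ that splits all tori of $\bG_{\IQ_p}$. Let $\tilde x=[h,g]$ lift one of the $x_i$. Put
\[
\nu=g_p^{-1}(\mathrm{Nm}_{F/\IQ_p}\circ\mu_h)g_p\colon\ \mathrm{Res}_{F/\IQ_p}\mathbb G_m\to\bG_{\IQ_p},
\]
where $\mu_h$ is the Hodge cocharacter of the Mumford--Tate torus of $h$. By the reciprocity law defining canonical models \cite[\S2.2]{Del79}, an element $w$ of the Weil group $W_F$ acts by $w\tilde x=\tilde x\,\nu(b)$. Here $b\in F^\times$ corresponds to $w$ under the suitably normalized Artin map.

We claim that $\nu(\sO_F^\times)\subset\sfK_p$. For $b\in\sO_F^\times$ we have $\tilde x\,\nu(b)=\tilde x\,k_0$ with $k_0\in\sfK_p$, since $x_i$ is unramified. So some $\delta\in\bG(\IQ)$ fixes $h$, lies in a conjugate of $\sfK^p$, and satisfies $g_p^{-1}\delta g_p=k_0\nu(b)^{-1}$. As $\delta$ centralizes the Mumford--Tate torus, $k_0$ and $\nu(b)$ commute. Thus the powers of $\delta$ are bounded in $\bG(\mathbb A_f)$. They are also bounded in $\bG(\mathbb R)$, where the stabilizer of $h$ is compact. So $\delta$ is torsion, and $\delta=1$ by neatness. The claim follows.

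There are finitely many $\bG(\IQ_p)$-conjugacy classes of maximal tori, hence finitely many classes of such $\nu$. In a given class, fix $b\in\sO_F^\times$ such that $\nu(b)$ generates a Zariski dense subgroup of the image of $\nu$. A member of the class is then determined by $\nu(b)$. The conjugacy class of this semisimple element is closed, so it meets $\sfK_p$ in a compact set, in which the $\sfK_p$-orbits are open. Hence only finitely many $\nu$ occur up to $\sfK_p$-conjugacy. We can therefore choose lifts $\tilde x_i$, almost all of which have the same $\nu$.

Define $\rho_i\colon I_K\to\sfK_p$ by $w\tilde x_i=\tilde x_i\rho_i(w)$. Almost all of these homomorphisms agree on the open subgroup $I_F$, so they converge uniformly to some $\rho$. The group $H=\rho(I_K)$ contains $\nu(\sO_F^\times)$ with finite index.

\textbf{Step 2: the fields at the limit.}
At each finite level, almost all $\tilde x_i$ are defined over one finite extension of $K^\ur$. So they have a limit in $\widetilde S(\sK_\infty)$. It determines a compatible system $\tilde\xi$ of points above $\xi$, and an embedding $L_\infty\subset\sK_\infty$ of the union of their completed residue fields. We have $L\subset\sK$.

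The stabilizer $\Pi\subset\bG(\IQ_p)$ of $\tilde\xi$ acts on $L_\infty$ by isometries over $K$, and $\Pi\cap\sfK_p=\Gal(L_\infty/L)$. The action is faithful. Indeed, $\xi$ lies over a generic point of the Shimura variety, so an element of the kernel is the identity on a component of $\widetilde S$. As $\bG(\IQ)$ is countable, it is then conjugate to an element of $\bG(\IQ)$ fixing an open subset of $\mathcal D$ pointwise. Such an element is trivial, since $\bG$ is adjoint with no compact $\IQ$-factor. Let $Q\subset\Pi$ be the normal subgroup acting trivially on the residue field. Then $Q\cap\sfK_p=I_L/I_{L_\infty}$, so $Q$ is closed in $\bG(\IQ_p)$.

The groups $I_K$ and $W_F$ preserve $L_\infty$ and act on it through $\rho$ and $\nu$. In particular $H\subset Q$ and $\nu(F^\times)\subset\Pi$. Put $L_0=L_\infty^H=L_\infty\cap\sK$. Let $a\in\nu(F^\times)$ come from an arithmetic Frobenius element of $W_F$, and let $q$ be the cardinality of the residue field of $F$. Then $a$ is an automorphism of $L_0$ that induces the $q$-th power map on its residue field $\kappa_0$. So $\kappa_0$ is perfect. It is infinite because $d\geq1$. Also, $\pi$ is a uniformizer of $L_0$.

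\textbf{Step 3: conjugates of $H$ are approximated.}
Since $\kappa_0$ is perfect, finite extensions of $L_0^\ur$ are given by Eisenstein polynomials, which stay irreducible over $\sK$. Hence $\Gal_\sK\to I_{L_0}$ is surjective, and so is $\Gal_{\sK L_\infty}\to I_{L_\infty}$.

Let $u\in\Pi$, and let $E/K^\ur$ be the fixed field of $J=\rho^{-1}(u^{-1}\sfK_pu)$. For almost all $i$, the image of $\tilde x_iu^{-1}$ in $S$ is a special point defined over $E$. The limit of these points lies over $\xi$. It is given by the restriction to $L$ of $L_\infty\xrightarrow{u^{-1}}L_\infty\subset\sK_\infty$. The image of $\Gal_{E^*}\to I_L$ contains $I_{L_\infty}$, because $J\supset\ker\rho$ implies $E^*\subset\sK L_\infty$. Its quotient by $I_{L_\infty}$ is $u\rho(J)u^{-1}=uHu^{-1}\cap\sfK_p$. By Lemma~\ref{lem:limit}, every element of $I_L$ with image in $uHu^{-1}$ is approximated by special points. It remains to show that the $\Pi$-conjugates of $H$ have dense union in $Q$.

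\textbf{Step 4: the structure of $Q$.}
We first prove:
\begin{equation}\label{eq:bounded}
\text{if $g\in Q$ and the elements $g_n=a^nga^{-n}$, $n\geq0$, are bounded, then $g\in H$.}
\end{equation}
Let $[\alpha]\in\widehat L_0$ be the Teichm\"uller lift of $\alpha\in\kappa_0^\times$. It is congruent modulo $\pi$ to an element of $L_0$, which has only finitely many translates under the $g_n$. So $|g_n[\alpha]/[\alpha]-1|\leq\epsilon$ for some $\epsilon<1$ and all $n$. Since $a[\alpha]=[\alpha]^q$,
\[
g[\alpha]/[\alpha]=a^{-n}\bigl((g_n[\alpha]/[\alpha])^{q^n}\bigr)\longrightarrow1 .
\]
The Teichm\"uller lifts generate $\widehat L_0$ topologically over $K$. So $g$ fixes $L_0$, which proves \eqref{eq:bounded}.

Let $\bT$ be the torus that is the image of $\nu$. Write $\mathrm{Lie}(Q)=\mathfrak u\oplus\mathfrak q'$, where the semisimple operator $\Ad(a)$ has eigenvalues of absolute value $>1$ on $\mathfrak u$ and $\leq1$ on $\mathfrak q'$. Applying \eqref{eq:bounded} to exponentials of small elements gives $\mathfrak q'=\mathrm{Lie}(H)=\mathrm{Lie}(\bT)$. The subalgebra $\mathfrak u$ is contracted by $a^{-1}$ and normalized by $\nu(F^\times)$. It is therefore the Lie algebra of a unipotent group $\bU$ normalized by $\bT$. We have $\bU(\IQ_p)\subset Q$, because $Q$ contains a neighborhood of $1$ in $\bU(\IQ_p)$ and is normalized by $a$.

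The group $Q$ normalizes the connected solvable group $\bU\bT$, whose Lie algebra is $\mathrm{Lie}(Q)$. Hence it normalizes $\bU$. The maximal $\IQ_p$-tori of $\bU\bT$ are conjugate under $\bU(\IQ_p)$ \cite[Thm.~19.2]{Bor91}. So each element of $Q$ has the form $ug$, where $u\in\bU(\IQ_p)$ and $g\in Q$ normalizes $\bT$. For such $g$, the elements $a^nga^{-n}g^{-1}$ lie in $Q\cap\bT(\IQ_p)$. This group is compact: $\nu(F^\times)$ has finite index in $\bT(\IQ_p)$, and $Q\cap\nu(F^\times)=\nu(\sO_F^\times)$ because no non-zero power of $a$ is trivial on $\kappa_0$. By \eqref{eq:bounded}, $g\in H$. We conclude that
\[
Q=\bU(\IQ_p)\,H .
\]

\textbf{Step 5: density.}
Let $ug\in Q$, with $u\in\bU(\IQ_p)$ and $g\in H$. The function $b\mapsto\det(\Ad(g\nu(b))-1\mid\mathfrak u)$ is regular on $\mathrm{Res}_{F/\IQ_p}\mathbb G_m$. It is non-zero when $\nu(b)=a^{-n}$ with $n$ large. So it is non-zero at elements $b\in\sO_F^\times$ arbitrarily close to $1$. For such $b$, put $g'=g\nu(b)\in H$. By induction on the central series, $y\mapsto yg'y^{-1}g'^{-1}$ is a bijection of $\bU(\IQ_p)$. Hence $ug'=yg'y^{-1}$ for some $y\in\bU(\IQ_p)\subset\Pi$. These elements tend to $ug$ as $b\to1$, and the proof is complete.
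\end{proof}

\begin{thebibliography}{DLMS}

\bibitem[Bor91]{Bor91} A.~Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.

\bibitem[BST]{BST} B.~Bakker, A.~N.~Shankar and J.~Tsimerman, \emph{Integral canonical models of exceptional Shimura varieties}, arXiv:2405.12392.

\bibitem[CD94]{CD94} G.~Christol and B.~Dwork, \emph{Modules diff\'erentiels sur des couronnes}, Ann. Inst. Fourier \textbf{44} (1994).

\bibitem[Del79]{Del79} P.~Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. \textbf{33}, part 2 (1979).

\bibitem[DLMS]{DLMS} H.~Du, T.~Liu, Y.~S.~Moon and K.~Shimizu, \emph{Log prismatic $F$-crystals and purity}, arXiv:2404.19603.

\bibitem[DMY]{DMY} H.~Diao, Y.~S.~Moon and Z.~Yao, \emph{A $p$-adic monodromy theorem for curves}, arXiv:2609.11106.

\bibitem[DR80]{DR80} B.~Dwork and P.~Robba, \emph{Effective $p$-adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. \textbf{259} (1980).

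\bibitem[Du]{Du} H.~Du, \emph{$p$-adic Hodge theory of de Rham local systems, II: semistable reduction theorem and monodromy}, arXiv:2612.02411.

\bibitem[DY]{DY} H.~Diao and Z.~Yao, \emph{Monodromy and rigidity of crystalline local systems}, arXiv:2509.19813.

\bibitem[Epp73]{Epp73} H.~Epp, \emph{Eliminating wild ramification}, Invent. Math. \textbf{19} (1973).

\bibitem[GY]{GY} H.~Guo and Z.~Yang, \emph{Pointwise criteria of $p$-adic local systems}, arXiv:2409.19742.

\bibitem[Ked10]{Ked10} K.~S.~Kedlaya, \emph{$p$-adic differential equations}, Cambridge University Press, 2010.

\bibitem[LZ17]{LZ17} R.~Liu and X.~Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. \textbf{207} (2017).

\bibitem[Mor14]{Mor14} K.~Morita, \emph{Crystalline and semi-stable representations in the imperfect residue field case}, Asian J. Math. \textbf{18} (2014).

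\bibitem[MW56]{MW56} R.~E.~MacKenzie and G.~Whaples, \emph{Artin--Schreier equations in characteristic zero}, Amer. J. Math. \textbf{78} (1956).

\bibitem[MY]{MY} K.~Madapusi and A.~Youcis, \emph{On canonicity for integral models of Shimura varieties with hyperspecial level}, arXiv:2604.06442.

\bibitem[Ogu84]{Ogu84} A.~Ogus, \emph{$F$-isocrystals and de Rham cohomology II: convergent isocrystals}, Duke Math. J. \textbf{51} (1984).

\bibitem[Ohk13]{Ohk13} S.~Ohkubo, \emph{The $p$-adic monodromy theorem in the imperfect residue field case}, Algebra Number Theory \textbf{7} (2013).

\bibitem[Ser79]{Ser79} J.-P.~Serre, \emph{Local fields}, Springer, 1979.

\bibitem[Shi22]{Shi22} K.~Shimizu, \emph{A $p$-adic monodromy theorem for de Rham local systems}, Compos. Math. \textbf{158} (2022).

\bibitem[SZ21]{SZ21} A.~N.~Shankar and R.~Zhou, \emph{Serre--Tate theory for Shimura varieties of Hodge type}, Math. Z. \textbf{297} (2021).

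\bibitem[Tat67]{Tat67} J.~Tate, \emph{$p$-divisible groups}, Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967.

\bibitem[Wor]{Wor} D.~Wortmann, \emph{The $\mu$-ordinary locus for Shimura varieties of Hodge type}, arXiv:1310.6444.

\end{thebibliography}

\end{document}
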